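# The sharp loss of minimal log discrepancy in del Pezzo fibrations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Han, Jiang and Luo proved that the minimal log discrepancy drops by at most $1/2$ from the total space of a conic bundle to its base. We prove that it drops by at most $1$ for Fano type fibrations of relative dimension two. This determines the optimal constant in Shokurov's conjecture: $\delta(2,\epsilon)=\epsilon-1$ for all $\epsilon\ge 6/5$. For toric fibrations of any relative dimension $d$ we show that the sharp loss is $d/2$.

## 1. Introduction

We work with quasi-projective varieties over $\mathbb C$ and write $a(T,X,B)$ for the log discrepancy.

A *Fano type fibration* $\pi:(X,B)\to Z$ consists of a contraction of normal varieties and an $\mathbb R$-divisor $B$ such that:

- $K_X+B\sim_{\mathbb R,Z}0$;
- over the generic point of $Z$, the divisor $B$ is effective and $(X,B)$ is lc;
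- the generic fibre is of Fano type.

As in [HJL], the vertical coefficients of $B$ may be negative. Put $d=\dim X-\dim Z$.

Let $D$ be a prime divisor over $Z$. A prime divisor $T$ over $X$ *lies over $D$ with multiplicity* $m(T)\ge1$ if $\operatorname{ord}_T$ restricts to $m(T)\operatorname{ord}_D$ on $\mathbb C(Z)$. Set
$$t_D=\inf_{T\text{ over }D}\frac{a(T,X,B)}{m(T)} .$$
This is the lc threshold over the generic point of $D$, and $1-t_D$ is the coefficient of $D$ in the discriminant of the canonical bundle formula. For $z\in Z$ of codimension at least one, put
$$\operatorname{mld}(X/Z\ni z,B)=\inf_{T\text{ with image }\bar z}a(T,X,B),\qquad \operatorname{mld}(Z\ni z,B_Z+\mathbf M)=\inf_{D\text{ with centre }\bar z}t_D .$$
Let $\delta(d,\epsilon)$ be the infimum of the second number over all cases of relative dimension $d$ in which the first is at least $\epsilon$. Shokurov conjectured that $\delta(d,\epsilon)>0$ for $\epsilon>0$ (see [HJL, Conjecture 1.5]).

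### Previous results

- Han, Jiang and Luo [HJL, Theorem 1.7] proved $\delta(1,\epsilon)=\epsilon-\frac12$ for $\epsilon\ge1$. They deduced that the base of a canonical conic bundle is $\frac12$-lc.
- B. Chen [Ch1] completed the case $d=1$. He proved $\delta(1,\epsilon)=\frac{(2n+1)\epsilon-1}{2n(n+1)}$ for $\frac1{n+1}\le\epsilon\le\frac1n$.
- Birkar [Bir] proved the conjecture for $\epsilon$-lc pairs in all dimensions; see also Birkar–B. Chen [BC].
- Bie, Du and Yu [BDY], building on Jiao [Jia], obtained relative discrepancy bounds of order $\epsilon^{2^d}$ for $\epsilon\le1$, without optimal constants.
- The toric case was studied in [AB, BCy], and [Ch2] gives explicit toric bounds of order $\epsilon^{2^d}$.
- Mori and Prokhorov [MP] showed that fibres of terminal del Pezzo Mori fibrations over curves have multiplicity at most $6$.

To my knowledge, no value of $\delta(d,\epsilon)$ with $d\ge2$ and $\epsilon>0$ was known.

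### New results

**Theorem A.** *Let $\pi:(X,B)\to Z$ be a Fano type fibration with $d\le2$. For every prime divisor $D$ over $Z$ there is a prime divisor $T$ over $D$ with*
$$m(T)=1\quad\text{and}\quad a(T,X,B)\le t_D+\frac d2 .$$
*Consequently, for every $z\in Z$ of codimension at least one,*
$$\operatorname{mld}(Z\ni z,B_Z+\mathbf M)\ \ge\ \operatorname{mld}(X/Z\ni z,B)-\frac d2. \tag{1}$$
*If $B$ is a $\mathbb Q$-divisor and the right side is nonnegative, one can choose $M_Z\ge0$ representing the moduli part so that $\operatorname{mld}(Z\ni z,B_Z+M_Z)$ satisfies the same bound.*

The case $d=1$ is the theorem of [HJL], with a different proof. The case $d=2$ is new, and it is optimal.

**Theorem B.** *We have $\delta(2,\epsilon)=\epsilon-1$ for every $\epsilon\ge 6/5$.*

**Corollary C.** *Let $X\to Z$ be a $\mathbb Q$-factorial terminal Mori fibre space of relative dimension two, with $rK_X$ Cartier. Then $Z$ is $\frac1r$-lc. In particular, if $X$ is Gorenstein then $Z$ is canonical. The bound is sharp for $r=1,2,3$.*

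The next two results hold in every relative dimension.

**Corollary D.** *Theorem A holds for any $d$ if $B$ is a $\mathbb Q$-divisor and $\pi$ is a composition of contractions of relative dimension at most two.*

**Theorem E.** *Let $X\to Z$ be a toric contraction of relative dimension $d$. Let $\Delta\ge0$ be torus-invariant, with $(X,\Delta)$ lc and $-(K_X+\Delta)$ nef over $Z$, and define $t_D$ using $\Delta$. Then over every toric divisor $D$ over $Z$ there is a $T$ with $m(T)=1$ and $a(T,X,\Delta)\le t_D+d/2$.*

*If moreover $K_Z$ is $\mathbb Q$-Cartier and $\bar z\subsetneq Z$ is torus-invariant, then*
$$\operatorname{mld}(Z\ni z)\ge\operatorname{mld}(X/Z\ni z,\Delta)-\frac d2 .$$
*The constant $d/2$ is sharp for every $d$.*

I expect (1) to hold for all $d$, but do not prove it. For $d=2$, inequality (1) gives nothing when $\epsilon\le1$, and I do not determine $\delta(2,\epsilon)$ for $\epsilon<6/5$. Section 7 shows that $\delta(2,1)\le1/9$.

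### Method

We reduce to a degeneration over a curve which, after a cyclic base change, has a klt central fibre $S$ with an automorphism $g$. This step follows the construction of special degenerations by Li and Xu [LX].

The imaginary part of the holomorphic Lefschetz formula for $g$ then gives a fixed point of "virtual age" at most $1$. This step is related to the use of orbifold Riemann–Roch in [MP].

The fixed point may be singular on $S$, and arcs through it need not survive the smoothing. We show that enough of them survive when the virtual age is at most $1$. This uses jet counts in the style of Tsen–Lang, Ein–Mustață–Yasuda [EMY] and Loeser–Sebag [LS].

## 2. Reduction to a plt model over a curve

The case $d=0$ is trivial, so let $d\in\{1,2\}$. Fix $D$. Replace $Z$ by a smooth model on which $D$ is a divisor, $X$ by the normalized graph, and $B$ by its crepant pullback. We shrink $Z$ freely around the generic point of $D$.

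Let $\mu:Y\to X$ be a log resolution of $B+\pi^*D$. Write $K_Y+B_Y=\mu^*(K_X+B)$ and $\mu^*\pi^*D=\sum m_iF_i$.

**Lemma 2.1.** *We have $t_D=\min_i a(F_i,X,B)/m_i$. If $m(T)=1$, then some $F_i$ has $m_i=1$ and $a(F_i,X,B)\le a(T,X,B)$.*

*Proof.* The horizontal coefficients of $B_Y$ are at most $1$, so $(Y,B_Y^{\rm hor}+\sum F_i)$ is sub-lc. Thus every $T$ over $D$ satisfies
$$a(T,X,B)\ge\sum_i a(F_i,X,B)\operatorname{ord}_T(F_i),\qquad m(T)=\sum_i m_i\operatorname{ord}_T(F_i).$$
Both claims follow. ∎

So the first assertion of Theorem A says that some $m_i$ equals $1$ and that
$$\min_{m_i=1}a(F_i,X,B)\le\min_i\frac{a(F_i,X,B)}{m_i}+\frac d2. \tag{2}$$

Restrict to a general complete intersection curve in $Z$, near one of its intersection points with $D$. By Bertini's theorem and adjunction, this gives a Fano type fibration with the same set of pairs $(m_i,a(F_i,X,B))$. We may therefore assume that $Z$ is a smooth affine curve and $D=z$ is a point.

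We reduce (2) to the following statement.

**Proposition 2.2.** *Let $X$ be $\mathbb Q$-factorial and of Fano type over a smooth curve $Z$, with smooth generic fibre of dimension $d\in\{1,2\}$. Suppose that $\pi^*z=mE$ with $E$ prime, and that $(X,E)$ is plt. Then some $T$ over $z$ has $m(T)=1$ and $a(T,X,E)\le d/2$.*

*Proof that Proposition 2.2 implies (2).* Condition (2) is closed in the coefficients of $B_Y$. It is unchanged by adding a multiple of the fibre.

*Step 1: perturbation.* Let $H\ge0$ be a Cartier divisor on $X$, ample over $Z$. The generic fibre $X_\eta$ has a klt $\mathbb Q$-boundary $\Delta$ with $K_{X_\eta}+\Delta\sim_{\mathbb Q}0$ whose support contains $H_\eta$. Extend its crepant pullback to a divisor $\Delta_Y$ with $K_Y+\Delta_Y\sim_{\mathbb Q,Z}0$.

By Kodaira's lemma, after replacing $Y$ by a higher model, there is $N_0\ge0$ with $\mu^*H-N_0$ ample over $Z$. We may assume that all these divisors and the fibre together have simple normal crossing support. For $0<\kappa\ll\lambda\ll1$ put
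$$\Theta=(1-\lambda)B_Y+\lambda\Delta_Y+\kappa(N_0-\mu^*H).$$
Then $\Theta$ is arbitrarily close to $B_Y$, and:

- $-(K_Y+\Theta)$ is ample over $Z$;
- the horizontal coefficients of $\Theta$ are less than $1$;
- the horizontal components with negative coefficient are $\mu$-exceptional.

Increasing coefficients slightly preserves these properties. So we may assume that $\Theta$ is rational and that $\min_i a(F_i,Y,\Theta)/m_i$ is attained by exactly one component $E$. Add a multiple of the fibre to make this minimum zero. It suffices to prove (2) for $\Theta$.

*Step 2: a minimal model.* Take a general $A\ge0$ with small coefficients and $K_Y+\Theta+A\sim_{\mathbb Q,Z}0$. Write $\Theta=\Theta^+-\Theta^-$ for the positive and negative parts. For a small rational $\kappa'>0$ put
$$\Gamma=\Theta^++A+\kappa'\sum_{F_i\ne E}F_i,\qquad N=\Theta^-+\kappa'\sum_{F_i\ne E}F_i .$$
Then $(Y,\Gamma)$ is plt, $\lfloor\Gamma\rfloor=E$, and $K_Y+\Gamma\sim_{\mathbb Q,Z}N$.

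Subtracting a small multiple of the fibre from $\Gamma$ gives a klt boundary that is big over $Z$. By [BCHM], a $(K_Y+\Gamma)$-MMP over $Z$ ends with a $\mathbb Q$-factorial plt pair $(X',\Gamma')$ on which the transform $N'$ is semiample over $Z$. Only components of $N$ are contracted, so $E$ survives.

On the generic fibre $N$ is exceptional over $X_\eta$, so it has Iitaka dimension zero. Hence $N'$ is vertical. It is nef over $Z$ and does not contain $E$, so $N'=0$ by Zariski's lemma. Thus the fibre of $X'$ is supported on $E$, the pair $(X',\Gamma')$ is crepant to $(Y,\Theta+A)$, and $X'$ is of Fano type over $Z$.

Every curve contracted on the generic fibre is a component of $N$ and not of $\Gamma$. It is therefore $K$-negative, so the generic fibre stays smooth.

Proposition 2.2 now gives $T$ with $m(T)=1$ and
$$a(T,Y,\Theta+A)=a(T,X',\Gamma')\le a(T,X',E)\le d/2 .$$
By Lemma 2.1 applied to $(Y,\Theta+A)$, we may take $T$ among the $F_i$. This is (2) for $\Theta$. ∎

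## 3. A fixed point of small virtual age

Sections 3 and 4 prove Proposition 2.2. Shrink $Z$ so that $\pi$ is smooth over $Z\setminus\{z\}$ and $z$ is the divisor of a function $\tau$. Write $\mathbf e(c)=\exp(2\pi ic)$. All eigenvalues refer to the pullback action on functions.

### 3.1. Producing divisors of multiplicity one

Choose $r$ with $r(K_X+E)$ Cartier. We view a local generator $\theta$ of $\mathcal O_X(r(K_X+E))$ as a rational $r$-canonical form.

**Lemma 3.1.** *Suppose that a $Z$-morphism $\psi:\operatorname{Spec}\mathbb C[[s_1,\dots,s_d,\tau]]\to X$ satisfies*
$$\psi^*\theta=(\text{unit})\cdot\Big(\tau^{c}\,ds_1\wedge\dots\wedge ds_d\wedge\frac{d\tau}\tau\Big)^{\otimes r}.$$
*Then some $T$ has $m(T)=1$ and $a(T,X,E)\le c$.*

*Proof.* Take a log resolution $Y\to X$ of $(X,E)$ that is an isomorphism off $E$. The restriction of $\psi$ to the discrete valuation ring at $(\tau)$ lifts to $Y$.

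The function $\tau$ has order one in this ring. So the closed point lands on exactly one component $T$ of the fibre, and $m(T)=1$. There $Y\to Z$ is smooth, with relative coordinates $v_1,\dots,v_d$, and $\theta$ is a unit times
$$\big(\tau^{a(T,X,E)}dv_1\wedge\dots\wedge dv_d\wedge d\tau/\tau\big)^{\otimes r}.$$
The Jacobian $\det(\partial v_i/\partial s_j)$ has nonnegative order. Hence $c\ge a(T,X,E)$. ∎

### 3.2. The cyclic cover

Let $W$ be the normalization of the base change of $X$ by $t^m=\tau$, and let $S=(t=0)\subset W$. The map $W\to X$ is étale in codimension one, and $S$ is the pullback of $E$. So $(W,S)$ is plt, and the connected Cartier divisor $S$ is normal and klt [KM, 5.20, 5.50, 5.51].

The variety $W$ is of Fano type over the new base, so the higher direct images of $\mathcal O_W$ vanish. The sequence $0\to\mathcal O_W\xrightarrow{t}\mathcal O_W\to\mathcal O_S\to0$ gives
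$$H^0(S,\mathcal O_S)=\mathbb C,\qquad H^i(S,\mathcal O_S)=0\quad(i>0). \tag{3}$$

Let $g$ be the deck transformation with $g^*t=\mathbf e(1/m)t$. Suppose that $g$ fixes a smooth point of $S$. Then $W$ is smooth there and has coordinates $x_1,\dots,x_d,t$ with $g^*x_i=\mathbf e(a_i)x_i$ and $0\le a_i<1$. The substitution
$$x_i=\tau^{a_i}s_i,\qquad t=\tau^{1/m}$$
sends $g$-invariant functions into $\mathbb C[[s,\tau]]$. It satisfies Lemma 3.1 with $c=\sum a_i$.

If $d=1$, then $S=\mathbb P^1$. Either $g|_S$ is trivial, or it has two fixed points with weights $a$ and $1-a$. This proves Proposition 2.2 for $d=1$.

If $d=2$ and $g$ has infinitely many fixed points on $S$, then some smooth fixed point has a zero weight, and we get $c<1$. So from now on **$d=2$ and $g$ has finitely many fixed points on $S$.**

### 3.3. The Lefschetz formula

The surface $S$ has quotient singularities. Near a fixed point $P$ write $S=\mathbb C^2/\Gamma_P$, with $\Gamma_P$ acting freely in codimension one. The holomorphic Lefschetz formula for orbifolds ([Kaw], [Ver], [Dui, Ch. 14]) states that
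$$\sum_i(-1)^i\operatorname{tr}\big(g^*\mid H^i(S,\mathcal O_S)\big)=\sum_P\frac1{|\Gamma_P|}\sum_{\tilde g}\frac1{\det(1-d\tilde g)}, \tag{4}$$
where $\tilde g$ runs over the lifts of $g$ to $(\mathbb C^2,0)$. By (3), the left side is $1$.

Let $V\to(W,P)$ be the index-one cover of the analytic germ, of degree $n_P$, and put $S_V=(t=0)\subset V$. The pair $(V,S_V)$ is plt and $K_V$ is Cartier. So $S_V$ is smooth or Du Val, say $S_V=\mathbb C^2/\Gamma_0$ with $\Gamma_0\subset SL_2(\mathbb C)$ and $|\Gamma_P|=n_P|\Gamma_0|$.

The automorphism $g$ has $n_P$ lifts $h$ to $V$, each of finite order. Grouping the terms of (4) gives
$$1=\sum_P\frac1{n_P}\sum_hL(h),\qquad L(h)=\frac1{|\Gamma_0|}\sum_{\tilde g\text{ lifting }h|_{S_V}}\frac1{\det(1-d\tilde g)}. \tag{5}$$

Fix $h$ and linearize the finite group generated by $\Gamma_0$ and a lift of $h$. Then
$$\mathbb C[\mathbb C^2]^{\Gamma_0}=\mathbb C[x_1,x_2,x_3]/(f),$$
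where the $x_i$ and $f$ are homogeneous, of degrees $d_i$ and $d_f$, and
$$h^*x_i=\mathbf e(a_i)x_i,\qquad h^*f=\mathbf e(b)f,\qquad a_i,b\in(0,1].$$
If $S_V$ is smooth, we use a dummy variable and take $f=x_3$, $d_3=d_f=1$ and $a_3=b=\frac12$. In all cases $(\mathbb A^3,(f=0))$ is plt. Define the *virtual age*
$$\rho(h)=a_1+a_2+a_3-b .$$

**Lemma 3.2.** *If $L(h)\ne0$, then $0<\rho(h)<2$, and $L(h)$ is a positive real multiple of $\exp(\pi i(1-\rho(h)))$.*

*Proof.* Molien's formula for the graded trace of $h$ on the invariant ring gives
$$L(h)=\lim_{q\to1}\frac{1-\mathbf e(b)q^{d_f}}{\prod_i(1-\mathbf e(a_i)q^{d_i})}.$$
The limit is finite because the fixed point is isolated. For $0<c<1$ we have
$$1-\mathbf e(c)=2\sin(\pi c)\exp\big(\pi i(c-\tfrac12)\big). \tag{6}$$
Since the limit is finite and nonzero, there are two cases.

Suppose that $b=1$. Then exactly one $a_i$, say $a_3$, equals $1$. The two vanishing factors contribute $d_f/d_3>0$, and $\rho(h)=a_1+a_2\in(0,2)$. Formula (6) gives the argument of $L(h)$.

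Suppose that $b<1$. Then all $a_i<1$, and (6) again gives the argument. Give $x_i$ the weight $a_i$. Every monomial of $f$ has positive weight congruent to $b$ modulo $1$, so $\operatorname{wt}(f)\ge b$. The plt property gives $\sum a_i>\operatorname{wt}(f)$, hence $\rho(h)>0$. The same reasoning with the weights $1-a_i$ and $1-b$ gives $2-\rho(h)>0$. ∎

If every nonzero term of (5) had $\rho(h)>1$, each would have negative imaginary part, and their sum could not be $1$. Hence **some $h$ has $\rho(h)\le1$.**

## 4. From the fixed point to a divisor

The next proposition completes the proof of Proposition 2.2.

**Proposition 4.1.** *If $\rho=\rho(h)\le1$, then some $T$ has $m(T)=1$ and $a(T,X,E)\le\rho$.*

*Proof.* Lift the $x_i$ to $h$-eigenfunctions on $V$. Then $V=(\Phi(x,t)=0)\subset(\mathbb C^4,0)$, and we can arrange that $\Phi(x,0)=f$ and $h^*\Phi=\mathbf e(b)\Phi$.

Give $x_i$ the weight $a_i$ and $t$ the weight $1/m$. Every monomial of $\Phi$ has weight in $b+\mathbb Z_{\ge0}$, and only finitely many monomials have a given weight. Therefore
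$$G_u(y,\tau):=\tau^{-b}\,\Phi(\tau^{a_1}y_1,\tau^{a_2}y_2,\tau^{a_3}y_3,\ u\tau^{1/m})\ \in\ \mathbb C[y,u][[\tau]].$$
Put $R=\mathbb C[[\tau]]$. For $N\ge1$ and $u\in\mathbb C$ define
$$J_N(u)=\{y\in(R/\tau^N)^3:\ G_u(y,\tau)\equiv0\bmod\tau^N\}\subset\mathbb A^{3N}.$$
This set is cut out by $N$ equations, which are polynomial in $u$ and in the coefficients of $y$. Let $M$ be a common denominator of the $a_i$ and $1/m$, and put $\sigma=\tau^{1/M}$.

**Step 1: $\dim J_N(0)\le2N$.**

Let $c$ be the codimension of $J_N(0)$. Note that $G_0=\tau^{-b}f(\tau^{a}y)$ is a polynomial. Consider the arcs in $\mathbb A^4_{y,\tau}$ with $\operatorname{ord}\tau=1$ and $\operatorname{ord}G_0\ge N$. Reparametrizing each arc by $\tau$ shows that this contact locus has codimension $c+1$.

On a smooth variety, the codimension of a contact locus is the least log discrepancy of an integer-valued divisorial valuation satisfying the same order conditions [ELM, Theorems A and 2.1]. So there is a divisorial valuation $w$ with
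$$w(y_i)\ge0,\qquad w(\tau)=1,\qquad w(G_0)\ge N,$$
whose log discrepancy for the pair $(\mathbb A^4_{y,\tau},(\tau=0))$ is $c$.

Extend $w$, without rescaling, to $\mathbb C(y,\sigma)=\mathbb C(x,\sigma)$, where $x_i=\tau^{a_i}y_i$. We have
$$dx_1\wedge dx_2\wedge dx_3\wedge\frac{d\sigma}\sigma=\frac{\tau^{\sum a_i}}M\,dy_1\wedge dy_2\wedge dy_3\wedge\frac{d\tau}\tau .$$
So the log discrepancy of $w$ for $(\mathbb A^4_{x,\sigma},(\sigma=0))$ is $c+\sum a_i$. Also $w(f)\ge b+N$, and the centre of $w$ on $\mathbb A^4_{x,\sigma}$ is the origin.

The pair $(\mathbb A^4_{x,\sigma},(f=0)+(\sigma=0))$ is a product of two plt pairs. It is lc, and the origin is not an lc centre. Hence
$$c+\sum a_i-b-N>0 .$$
Thus $c>N-\rho\ge N-1$, and so $c\ge N$. This is where we use $\rho\le1$.

**Step 2: $J_N(1)$ is nonempty, of dimension at least $2N$.**

The set $\{(y,u):y\in J_N(u)\}\subset\mathbb A^{3N+1}$ contains $(0,0)$ and is defined by $N$ equations. So it has dimension at least $2N+1$. By Step 1 it contains a point $(y,u)$ with $u\ne0$.

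Choose $\lambda$ with $u\lambda^{M/m}=1$ and substitute $\lambda\sigma$ for $\sigma$. This shows that $\big(\lambda^{Ma_i}y_i(\lambda^M\tau)\big)_i$ lies in $J_N(1)$. Being nonempty and defined by $N$ equations, $J_N(1)$ has dimension at least $2N$.

**Step 3: a smooth family of solutions.**

Write $G=G_1$ and $\mathfrak X=\operatorname{Spf}\mathbb C[y][[\tau]]/(G)$. The function $t$ is a submersion on $V\setminus S_V$, so a power of $t$ lies in $(\Phi,\partial_{x_1}\Phi,\partial_{x_2}\Phi,\partial_{x_3}\Phi)$. Substituting, and keeping the terms with integral powers of $\tau$, we get
$$\tau^{\nu_0}\in(G,\partial_1G,\partial_2G,\partial_3G)$$
for some $\nu_0$, where $\partial_i=\partial/\partial y_i$. So the generic fibre of $\mathfrak X$ is smooth, and it carries the nowhere vanishing form $\omega=dy_1\wedge dy_2/\partial_3G$.

By Néron smoothening [BS, Theorem 3.1], there is a smooth formal $R$-scheme $\mathfrak U$ of finite type with a morphism $\mathfrak U\to\mathfrak X$ that is an open immersion on generic fibres and a bijection on $R$-points. Let $U_1,\dots,U_l$ be the components of its special fibre, and let $k_i$ be the order of $\omega$ along $U_i$.

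*We claim that some $k_i\le0$.* Take $N$ large compared with $\nu_0$ and all the $k_i$.

For $y\in J_N(1)$, put $\nu=\min_p\operatorname{ord}\partial_pG(y)$, so that $\nu\le\nu_0$, and put $n=N-\nu$. By Hensel's lemma, $y$ agrees modulo $\tau^n$ with an exact solution of $G=0$. That solution is the image of some $\gamma\in\mathfrak U(R)$, which meets some $U_i$.

Fix $\nu$ and $i$. By the formula for $\omega$ and its two symmetric versions, the $2\times2$ minors of the differential of $\mathfrak U\to\mathbb A^3$ at $\gamma$ have minimal order $j=\nu+k_i$. By the Smith normal form, the kernel of this differential on $(R/\tau^j)^2$ has dimension $j$.

Since $n\ge2j$, changing $\gamma$ by $\tau^{n-j}$ times a kernel vector does not change its image modulo $\tau^n$. The space $\mathfrak U(R/\tau^n)$ has dimension $2n$. Hence the images of all such $\gamma$ in $(R/\tau^n)^3$ form a set of dimension at most $2n-j$.

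The corresponding part of $J_N(1)$ therefore has dimension at most
$$2(N-\nu)-(\nu+k_i)+3\nu=2N-k_i .$$
There are finitely many pairs $(\nu,i)$, so Step 2 proves the claim.

**Step 4: conclusion.**

Take a closed point of a component $U_i$ with $k_i\le0$. The completed local ring of $\mathfrak U$ there is $\mathbb C[[s_1,s_2,\tau]]$, and $\omega=(\text{unit})\,\tau^{k_i}ds_1\wedge ds_2$.

The substitution $x_p=\tau^{a_p}y_p$, $t=\tau^{1/m}$ sends $h$-invariant functions on $V$ into this ring. Functions pulled back from $X$ are $h$-invariant. So we obtain a $Z$-morphism $\psi:\operatorname{Spec}\mathbb C[[s_1,s_2,\tau]]\to X$.

The map $V\to X$ is étale in codimension one, so $\theta$ pulls back to a unit times $\Omega^{\otimes r}$, where
$$\Omega=\frac{dx_1\wedge dx_2}{\partial_{x_3}\Phi}\wedge\frac{dt}t .$$
Under the substitution, $\Omega$ becomes $\frac1m\tau^{\rho}\,\omega\wedge d\tau/\tau$. Lemma 3.1 applies with $c=\rho+k_i\le\rho$. ∎

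## 5. Proofs of Theorem A and Corollaries C and D

**Proof of Theorem A.** Sections 2–4 prove the first assertion. If $D$ has centre $\bar z$, then $T$ has image $\bar z$. So
$$t_D\ge a(T,X,B)-d/2\ge\operatorname{mld}(X/Z\ni z,B)-d/2,$$
which gives (1).

For the last assertion we use the following theorem. If $B$ is a $\mathbb Q$-divisor, and $(X,B)$ is lc with $B$ effective over the generic point, then $\mathbf M$ is b-semiample. This is [PS] for $d=1$, was completed in [ABB+] for $d=2$, and is [BFMT] in general.

As in [HJL, §4.2], take a resolution $Z'\to Z$ on which $\mathbf M$ descends and is semiample. Choose it so that the preimage of $\bar z$ is a divisor having simple normal crossings with $B_{Z'}$. Let $M_Z$ be the pushforward of a general effective $L\sim_{\mathbb Q}\mathbf M_{Z'}$.

Then $(Z',B_{Z'}+L)$ is crepant to $(Z,B_Z+M_Z)$. It is sub-lc over a neighbourhood of $z$, because $(X,B)$ is. So $\operatorname{mld}(Z\ni z,B_Z+M_Z)$ is the minimum of $t_D$ over the divisors $D\subset Z'$ with centre $\bar z$, and (1) applies. ∎

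**Proof of Corollary C.** Assume that $Z$ is affine, and let $z$ have codimension at least two. In a Mori fibre space, $Z$ is $\mathbb Q$-factorial and no divisor on $X$ maps into $\bar z$. So every divisor with image $\bar z$ is exceptional over $X$, and has log discrepancy at least $1+\frac1r$.

A general effective $B\sim_{\mathbb Q,Z}-K_X$ does not change $\operatorname{mld}(X/Z\ni z)$, as one sees on a fixed log resolution. Since $B_Z\ge0$ and $M_Z\ge0$, Theorem A gives $\operatorname{mld}(Z\ni z)\ge\frac1r$. Sharpness is shown in Example 7.1. ∎

**Proof of Corollary D.** Factor $\pi$ as $X\to X_1\to Z$, where the first map has relative dimension $d_1\le2$, and use induction on the number of factors. Fix $D$.

Take a model $X_1'$ of $X_1$ on which the moduli part of $X\to X_1$ descends and is semiample, and on which the discriminant and the pullback of $D$ have simple normal crossings. Represent the moduli part by a general effective divisor on $X_1'$. This gives a Fano type fibration $(X_1,B_1)\to Z$, since images of Fano type varieties under contractions are of Fano type [PS, Lemma 2.8].

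For a divisor $P$ over $X_1$, let $t_P$ be the threshold for $X\to X_1$. Then $a(P,X_1,B_1)\le t_P$, with equality for the divisors $P\subset X_1'$ over $D$. In particular $t_D(X_1,B_1)\le t_D(X,B)$.

By induction and Lemma 2.1, some $P\subset X_1'$ of multiplicity one over $D$ has
$$t_P\le t_D(X,B)+(d-d_1)/2 .$$
Theorem A, applied to $X\to X_1$ and $P$, gives the required $T$. The other assertions follow as above. ∎

## 6. Toric fibrations

We need the following covering inequality. It is the inequality in Conjecture A of Codenotti, Santos and Schymura [CSS], who proved it for $d\le3$ and related it to a conjecture of González Merino and Schymura; see also [Kri]. I know of no earlier proof for general $d$.

**Proposition 6.1.** *If $P\subset\mathbb R^d$ is a lattice polytope with $0$ in its interior, then $\frac d2P+\mathbb Z^d=\mathbb R^d$.*

*Proof.* Choose a minimal set of vertices $v_0,\dots,v_k$ whose convex hull contains $0$. They span a subspace $U$ of dimension $k\ge1$, and $\sum\lambda_iv_i=0$ for some positive integers $\lambda_i$.

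We first show that $U\subset\frac k2P+\mathbb Z^d$. Let $x=\sum x_iv_i$. For every real $s$,
$$x\equiv\sum_i\{x_i+\lambda_is\}\,v_i\pmod{\mathbb Z^d},$$
where braces denote fractional parts. The right side lies in $\varphi(s)P$, where $\varphi(s)=\sum_i\{x_i+\lambda_is\}$.

Put $\Lambda=\sum\lambda_i$. The discontinuities of $\varphi$ cut $\mathbb R/\mathbb Z$ into at most $\Lambda$ half-open intervals, of lengths $\ell_j$. On each of them $\varphi$ is linear of slope $\Lambda$. By Cauchy–Schwarz,
$$\frac{k+1}2=\int_0^1\varphi\ \ge\ \min\varphi+\frac\Lambda2\sum_j\ell_j^2\ \ge\ \min\varphi+\frac12 .$$
So $\min\varphi\le k/2$, as required.

The image of $P$ in $\mathbb R^d/U$ is a lattice polytope with $0$ in its interior. By induction on $d$,
$$\mathbb R^d=\tfrac{d-k}2P+U+\mathbb Z^d\subset\tfrac d2P+\mathbb Z^d. \qquad ∎$$

**Proof of Theorem E.** We may assume that $Z$ is affine, given by a cone $C$. The contraction is given by a surjection of lattices $p:N\to N'$, and the fan of $X$ has support $p_{\mathbb R}^{-1}(C)$.

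Let $A$ be the log discrepancy function of $(X,\Delta)$ on this support. It is positively homogeneous and takes values in $[0,1]$ on primitive ray generators. It is convex because $-(K_X+\Delta)$ is nef over $Z$.

The cones contained in $\ker p_{\mathbb R}$ form a complete fan. The convex hull $P$ of their primitive ray generators therefore has $0$ in its interior, and $A\le1$ on $P$.

Let $D$ correspond to a primitive vector $u\in C\cap N'$. A toric log resolution shows that $t_D=\min\{A(x):p(x)=u\}$. Choose $x$ attaining the minimum. By Proposition 6.1 there is $w\in N$ with $p(w)=u$ and $w-x\in\frac d2P$. The vector $w$ is primitive. Its divisor $T$ has $m(T)=1$ and
$$a(T,X,\Delta)=A(w)\le A(x)+A(w-x)\le t_D+d/2 .$$

Now suppose that $K_Z$ is $\mathbb Q$-Cartier. Write $u=\sum c_iu_i$, where $c_i\ge0$ and the $u_i$ are the primitive generators of $C$. For each $i$, some primitive ray generator $v_i$ of $X$ has $p(v_i)=m_iu_i$ with $m_i\ge1$. Hence
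$$t_D\le A\Big(\sum c_iv_i/m_i\Big)\le\sum c_i=a(D,Z,0).$$
Since $\operatorname{mld}(Z\ni z)$ is computed by a toric divisor, the inequality follows. Sharpness is shown in Example 7.2. ∎

## 7. Sharpness

Let $S$ be a smooth Fano variety of dimension $d$ with an automorphism $g$ of order $m$. The *age* of $g^j$ at a fixed point is $\sum a_i$, where its eigenvalues there are $\mathbf e(a_i)$ with $0\le a_i<1$. Let $\alpha_j$ be the least age of $g^j$, so that $\alpha_m=0$.

Let $g$ multiply the coordinates of $\mathbb A^n$ by $\mathbf e(1/m)$, and consider
$$X=(S\times\mathbb A^n)/\langle g\rangle\ \longrightarrow\ Z=\mathbb A^n/\langle g\rangle .$$
The action on $S\times\mathbb A^n$ is free in codimension one, so $-K_X$ is ample over $Z$.

*The case $n=1$.* Let $E$ be the reduced central fibre. Locally $X$ is a diagonal quotient of $\mathbb C^{d+1}$. If $m(T)=j$, the orders of the coordinates along $T$ form a vector $(w_1,\dots,w_d,j/m)$ that represents $g^j$ modulo $\mathbb Z^{d+1}$. Since the toric boundary is lc,
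$$a(T,X,E)\ge\sum w_i\ge\alpha_j .$$
For $s>0$ put $B=H+(1-ms)E$, where $H\sim_{\mathbb Q,Z}-K_X$ is general and effective. The fibre components $T$ on a fixed log resolution satisfy $a(T,X,B)=a(T,X,E)+s\,m(T)$. Therefore
$$\operatorname{mld}(Z\ni0,B_Z+\mathbf M)=s,\qquad\operatorname{mld}(X/Z\ni0,B)\ge\min_{1\le j\le m}(\alpha_j+js). \tag{7}$$

*The case $n\ge2$.* With no boundary, the same computation gives
$$\operatorname{mld}(Z\ni0)=\frac nm,\qquad\operatorname{mld}(X/Z\ni0)=\min_{1\le j\le m}\Big(\alpha_j+\frac{jn}m\Big). \tag{8}$$

**Example 7.1 (proof of Theorem B).** Let $S$ be the toric del Pezzo surface of degree $6$, and let $g$ be the rotation of order $6$ of its fan. For $n=1$ this gives a fibre of multiplicity $6$, as in [MP].

For $1\le j\le5$, all fixed points of $g^j$ lie in the torus and have eigenvalues $\mathbf e(\pm j/6)$. So $\alpha_j=1$. The minimum in (7) is $\min(1+s,6s)$, which equals $1+s$ when $s\ge1/5$.

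Taking $s=\epsilon-1$ gives $\delta(2,\epsilon)\le\epsilon-1$ for $\epsilon\ge6/5$. Theorem A gives the reverse inequality. ∎

For $n=6,3,2$, the same construction gives terminal Mori fibre spaces of index $r=1,2,3$. By (8) their bases have $\operatorname{mld}(Z\ni0)=1/r$. So Corollary C is sharp in these cases, and the loss of $1$ already occurs with no boundary.

**Example 7.2.** Let $S=\mathbb P^d$, $m=d+1$ and $g=\operatorname{diag}(\mathbf e(i/m))_{0\le i\le d}$. For $1\le j\le m$,
$$\alpha_j=\sum_{i=0}^d\Big\{\frac{ij}m\Big\}=\frac{m-\gcd(j,m)}2\ge\frac{m-j}2 .$$
For $s\ge\frac12$ the minimum in (7) is therefore $\frac d2+s$. Hence
$$\delta(d,\epsilon)\le\epsilon-\frac d2\qquad\text{for all }d\text{ and all }\epsilon\ge\frac{d+1}2 .$$
These fibrations are toric, so (8) with $n\ge d+1$ shows that Theorem E is sharp.

**Example 7.3.** Let $S=\mathbb P^2$ and $g=\operatorname{diag}(1,\mathbf e(3/9),\mathbf e(5/9))$, acting on the homogeneous coordinates. Then
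$$9(\alpha_1,\dots,\alpha_9)=(8,7,6,5,4,3,5,7,0),$$
so $\alpha_j+j/9\ge1$ for all $j$. For $n=1$ we obtain a canonical del Pezzo fibration with a fibre of multiplicity $9$. By (7), $\delta(2,1)\le1/9$. I do not know whether equality holds.

## References

- [AB] V. Alexeev, A. Borisov, *On the log discrepancies in toric Mori contractions*, Proc. Amer. Math. Soc. 142 (2014).
- [ABB+] K. Ascher, D. Bejleri, H. Blum, K. DeVleming, G. Inchiostro, Y. Liu, X. Wang, *Moduli of boundary polarized Calabi–Yau pairs*, arXiv:2307.06522.
- [BC] C. Birkar, B. Chen, *Singularities on vertical ε-log canonical Fano fibrations*, arXiv:2412.09382.
- [BCHM] C. Birkar, P. Cascini, C. Hacon, J. McKernan, *Existence of minimal models for varieties of log general type*, J. Amer. Math. Soc. 23 (2010).
- [BCy] C. Birkar, Y. Chen, *Singularities on toric fibrations*, Sb. Math. 212 (2021).
- [BDY] P. Bie, P. Du, Z. Yu, *Sharp polynomial upper bounds for anticanonical volumes*, arXiv:2610.10537.
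- [BFMT] B. Bakker, S. Filipazzi, M. Mauri, J. Tsimerman, *Baily–Borel compactifications of period images and the b-semiampleness conjecture of Prokhorov and Shokurov*, arXiv:2508.19215.
- [Bir] C. Birkar, *Singularities on Fano fibrations and beyond*, arXiv:2305.18770.
- [BS] S. Bosch, K. Schlöter, *Néron models in the setting of formal and rigid geometry*, Math. Ann. 301 (1995).
- [Ch1] B. Chen, *Optimal bound for singularities on Fano type fibrations of relative dimension one*, arXiv:2210.08469.
- [Ch2] B. Chen, *Effective bound for singularities on toric fibrations*, preprint (2023).
- [CSS] G. Codenotti, F. Santos, M. Schymura, *The covering radius and a discrete surface area for non-hollow simplices*, Discrete Comput. Geom. 67 (2022).
- [Dui] J. J. Duistermaat, *The Heat Kernel Lefschetz Fixed Point Formula for the Spin-c Dirac Operator*, Birkhäuser, 1996.
- [ELM] L. Ein, R. Lazarsfeld, M. Mustață, *Contact loci in arc spaces*, Compos. Math. 140 (2004).
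- [EMY] L. Ein, M. Mustață, T. Yasuda, *Jet schemes, log discrepancies and inversion of adjunction*, Invent. Math. 153 (2003).
- [HJL] J. Han, C. Jiang, Y. Luo, *Shokurov's conjecture on conic bundles with canonical singularities*, arXiv:2104.15072.
- [Jia] J. Jiao, *Boundedness of minimal modifications*, arXiv:2610.05638.
- [Kaw] T. Kawasaki, *The Riemann–Roch theorem for complex V-manifolds*, Osaka J. Math. 16 (1979).
- [KM] J. Kollár, S. Mori, *Birational Geometry of Algebraic Varieties*, Cambridge University Press, 1998.
- [Kri] K. Krivokuća, *Upper bounds on covering minima of convex bodies*, arXiv:2601.15173.
- [LS] F. Loeser, J. Sebag, *Motivic integration on smooth rigid varieties and invariants of degenerations*, Duke Math. J. 119 (2003).
- [LX] C. Li, C. Xu, *Special test configuration and K-stability of Fano varieties*, Ann. of Math. 180 (2014).
- [MP] S. Mori, Y. Prokhorov, *Multiple fibers of del Pezzo fibrations*, Proc. Steklov Inst. Math. 264 (2009).
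- [PS] Y. Prokhorov, V. Shokurov, *Towards the second main theorem on complements*, J. Algebraic Geom. 18 (2009).
- [Ver] M. Vergne, *Equivariant index formulas for orbifolds*, Duke Math. J. 82 (1996).
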